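\documentclass[11pt]{article}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H^1}
\newcommand{\UD}{\mathbb D}
\title{The Surface Term in Mordell's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
Let $M_n$ be the largest product of squared pairwise distances of $n$ complex numbers whose squared moduli sum to $n$. Its value is known for $n\le9$. We prove that
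\[
\log M_n=\Big(\frac{\log2}2-\frac14\Big)n^2+\frac n2\log n+n\log\frac{\sqrt3\,\Gamma(1/3)^3}{4\pi^{3/2}}-\sigma\sqrt n+o(\sqrt n)
\]
for a constant $\sigma>0$. The first three terms follow from the work of Sandier and Serfaty and the recent proof that the triangular lattice is universally optimal, which we also use. The existence and sign of the fourth term are new. We identify $\sigma$ through a partition problem on the disc. In every maximizer all but $O(\sqrt n)$ points have a nearly regular hexagon of neighbors, and along subsequences the lattice orientation converges to a solution of the partition problem.
\end{abstract}

\section{Introduction and main results}
For $z\in\mathbb C^n$ put $N=\binom n2$ and
\[
Q(z)=\sum_i|z_i|^2,\qquad \Delta(z)=\prod_{i<j}|z_i-z_j|^2,\qquad M_n=\max_{Q(z)=n}\Delta(z).
\]
Mordell's problem is to find $M_n$ and the maximizers. Ji, Xu and Yu \cite{jxy} solved it through $n=9$, where every maximizer is a regular polygon with or without its center. They also showed that neither shape is optimal for $n\ge10$, and left that range open. We determine $M_n$ up to a factor $e^{o(\sqrt n)}$ and describe the configurations that replace the polygons when $n$ is large.

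Let $\Lambda$ be the triangular lattice of covolume one, with side $s_\triangle=(4/3)^{1/4}$. Fix a sufficiently small $\varepsilon_0>0$. A point $x$ of a planar set $X$ is \emph{hexagonal} if $B(x,3s_\triangle/2)$ contains exactly six other points of $X$, its \emph{neighbors}, and these lie within $\varepsilon_0$ of the six vertices of a regular hexagon with center $x$ and side $s_\triangle$. All other points of $X$ are \emph{defects}. We rescale a maximizer to $X=\{\sqrt{(n-1)/(2\pi)}\,z_i\}$.

\begin{theorem}\label{main}
There is a constant $\sigma\in(0,\infty)$ such that, as $n\to\infty$,
\begin{equation}\label{expansion}
\log M_n=\Big(\frac{\log2}2-\frac14\Big)n^2+\frac n2\log n+c_\triangle n-\sigma\sqrt n+o(\sqrt n),
\end{equation}
where $c_\triangle=\log\big(\sqrt3\,\Gamma(1/3)^3/(4\pi^{3/2})\big)=0.4021\ldots$. Moreover:
\begin{enumerate}
\item[(i)] Every rescaled maximizer has $O(\sqrt n)$ defects.
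\item[(ii)] One has $\sigma=2\sqrt\pi\min\cF$, where $\cF$ is the energy \eqref{functional} of a division of the unit disc into grains of constant orientation.
\item[(iii)] Every sequence of maximizers with $n\to\infty$ has a subsequence whose orientation fields (Section~\ref{orient}), rescaled to the unit disc, converge in $L^1$ to a minimizer of $\cF$.
\end{enumerate}
\end{theorem}

The early history, including the work of Mordell and Chalk, is given in \cite{jxy}; the five-point case is treated in \cite{wang,xdy}. The maximizers are also the ground states of the planar Coulomb gas in a quadratic potential. Campbell and Ziff studied them numerically as vortex patterns \cite{cz}. Sandier and Serfaty obtained \eqref{expansion} with error $o(n)$ and with the linear coefficient expressed by a minimal renormalized energy \cite{ss}. Petrache and Serfaty reduced the evaluation of that minimum to the Cohn--Kumar conjecture \cite{ps}, whose energy form was proved in a 2026 preprint of OpenAI. We use the following special case.

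\begin{theorem}[{\cite[Theorem 1.1]{oai}}]\label{universal}
Let $X\subset\mathbb R^2$ be periodic of density one, and let $\alpha>0$. The mean over $x\in X$ of $\sum_{y\in X\setminus\{x\}}e^{-\alpha|x-y|^2}$ is at least $\sum_{\lambda\in\Lambda\setminus\{0\}}e^{-\alpha|\lambda|^2}$.
\end{theorem}

This is our only computer-assisted input. Its authors also report a Lean formalization. Muratov and Simon have announced a bound for the number of defects of well-separated configurations on a torus \cite{ms}. Screening methods give energy estimates with errors of surface order; see \cite{as} and the earlier equidistribution theorem \cite{rns}. These results do not show that a term of order $\sqrt n$ has a limiting coefficient, nor do they give its sign.

The closest precedents for the partition problem concern other models. Lauteri and Luckhaus \cite{ll} and Fortuna, Garroni and Spadaro \cite{fgs} derived grain boundaries obeying the Read--Shockley law \cite{rs} from a semidiscrete elastic energy. Friedrich, Kreutz and Schmidt derived polycrystals from sticky discs \cite{fks}. We follow their scheme of compactness, cell formula, blow-up and polygonal approximation. In the present problem one must also preserve charge neutrality when pasting, allow the lattice frame to be multivalued, and straighten a curved boundary.

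Section 2 rewrites the problem in terms of an electric field. Section 3 counts defects, and Section 4 proves compactness of the orientations. Section 5 defines the interfacial energies and proves that the boundary energy is positive. Section 6 proves matching upper and lower bounds. Two technical lemmas are proved in the appendices.

Throughout, $n$ is large and $A\lesssim B$ means $A\le CB$ with an absolute constant. We use standard facts about $BV$ functions from \cite{afp}. We write $f(t)=t\log(8/t)$ for $0\le t\le2$ and $f(t)=f(2)$ for $t>2$. This function is nondecreasing, concave and subadditive.

\section{The field energy and common reductions}
\subsection{Necessary conditions at any maximizer}
Let $\pi R^2=n$ and $D=B(0,R)$. Optimizing over dilations shows that the rescaled maximizers are exactly the minimizers of $H=-\log\Delta+\pi Q$, and that
\begin{equation}\label{minH}
\min H=-\log M_n-N\log\frac{n-1}{2\pi}+N.
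\end{equation}
We call them \emph{ground states}. Let $\chi$ be a smooth radial probability density supported in $B(0,r_0)$, where $r_0\le1/20$. Put
\[
\rho_X=\sum_{x\in X}\chi(\cdot-x),\qquad h=\frac1{2\pi}\log|\cdot|*(\rho_X-1_D),\qquad E=\nabla h.
\]
Confinement and separation in the next lemma are well known; see \cite{aoc,rns}.

\begin{lemma}\label{apriori}
There is $c>0$ such that the points of a ground state lie in $D$ at distance at least $c$ from each other and from $\partial D$. Every point of $\overline D$ is within $1/c$ of $X$. For fixed $r_0$, all $z\in\mathbb C$ and all $z'\in\overline D$,
\begin{equation}\label{fieldbounds}
|h(z)-h(z')|\lesssim\log(2+|z-z'|),\qquad |E(z)|\lesssim\frac{\log(2+d)}{1+d},\quad d=\dist(z,D).
\end{equation}
\end{lemma}
\begin{proof}
The potential $V=\log|\cdot|*1_D$ equals $\pi|z|^2/2-\zeta$ plus a constant, where $\zeta=0$ on $\overline D$ and $\zeta>0$ outside. Put $g_j=\sum_{k\ne j}\log|z-x_k|-V$. Moving $x_j$ shows that $g_j-\zeta$ is largest at $x_j$. Outside $\overline D$ the function $g_j$ is subharmonic and tends to $-\infty$. Hence $g_j\le g_j(x_j)-\zeta(x_j)$ everywhere. Thus $x_j\in\overline D$, and $x_j$ maximizes $g_j$. Jensen's formula on $B(x_j,1)$ gives $|x_j-x_k|\ge e^{-\pi/2}$.

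Outside the discs $B(x_k,r_0)$ we have $2\pi h=g_j+\log|z-x_j|$. Also $2\pi h(x_j)-g_j(x_j)$ is a constant, and the Laplacian of $h$ is bounded. Therefore, for all $j$ and $z$,
\[
2\pi h(z)\le2\pi h(x_j)+\log(1+|z-x_j|)+C.
\]
Harnack's inequality gives $|h-h(x_k)|\le C$ on $B(x_k,1)$. Using the displayed bound with center $x_k$ and $z=x_j$, we get $2\pi h+\log|z-x_j|\ge2\pi h(x_j)-C$ on every circle $\partial B(x_k,r_0)$. The left side is superharmonic outside these circles and tends to $+\infty$, so the inequality holds there too. Thus $|h(z)-h(x_j)|\lesssim\log(2+|z-x_j|)$ for all $z$.

If $z\in\overline D$ is at distance $L\ge1$ from $X$, Green's formula on $B(z,L/2)$ now gives $L^2\lesssim\log(2+L)$. So $L$ is bounded. The first part of \eqref{fieldbounds} follows, and interior gradient estimates give the second.

Finally suppose that $\dist(x_j,\partial D)\to0$ along a sequence $n\to\infty$. Move $x_j$ to the origin and rotate. A subsequence of $g_j-g_j(x_j)$ converges to a function $g\le0$ with $g(0)=0$ and $\nabla g(0)=0$. Its Laplacian is $2\pi(\sum_{x\in X'}\delta_x-1_{\{\Im z<0\}})$, where $X'$ is a nonempty discrete subset of the closed lower half-plane and $0\notin X'$. By Hopf's lemma $g=0$ in the upper half-plane. Then $g+\pi\min(\Im z,0)^2$, which is harmonic off $X'$, vanishes identically. This contradicts its poles at $X'$.
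\end{proof}
From now on $r_0<c/4$ is a small absolute constant.

\subsection{States and their excess}
Let the \emph{background} $G$ be either the disc $D$ in the plane, or the whole of a large square torus, or an open band filling half of such a torus. We require $|G|$ to be an integer. A \emph{state} is a pair $(X,E)$ such that the closed discs $\overline B(x,r_0)$, $x\in X$, are disjoint and contained in $G$, the field $E$ is in $L^2$, and
\begin{equation}\label{gauss}
\dv E=\rho_X-1_G.
\end{equation}
This forces $\#X=|G|$. For given $X$, the gradient solution has the least $L^2$ norm.

Let $E_\triangle$ be the gradient of a $\Lambda$-periodic function with $\dv E_\triangle=\rho_\Lambda-1$, and let $w$ be the mean of $|E_\triangle|^2$. A \emph{crystal} is the image of $(\Lambda,E_\triangle)$ under a map $x\mapsto e^{i\theta}x+x_0$. Its \emph{orientation} is $e^{6i\theta}\in S^1$. The \emph{excess} of a state is $\int e$, where
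\[
e=|E|^2-w1_G.
\]
For a state on $D$ with its gradient field, Newton's theorem gives
\[
H(X)=\frac34n^2-\frac{n^2}2\log\frac n\pi+2\pi\int|E|^2-c_\chi n,
\]
with $c_\chi=-\iint\log|x-y|\chi(x)\chi(y)+\pi\int|x|^2\chi$. The same computation for $\Lambda$ shows that $2\pi w-c_\chi$ is the regular part at $0$ of its mean-zero periodic Green function with singularity $-\log|x|$. By Kronecker's limit formula this equals $-\log\big(2\pi(\sqrt3/2)^{1/2}|\eta(e^{i\pi/3})|^2\big)$, and $|\eta(e^{i\pi/3})|=3^{1/8}\Gamma(1/3)^{3/2}/(2\pi)$.

By Lemma~\ref{apriori}, a ground state is a state. So it has the least excess $\cE_n$ of all states on $D$. Equation \eqref{minH} becomes
\begin{equation}\label{reduction}
\log M_n=\Big(\frac{\log2}2-\frac14\Big)n^2+\frac n2\log n+c_\triangle n-2\pi\cE_n+O(1).
\end{equation}
We must prove that $\cE_n/R$ has a positive finite limit.

The density $e$ oscillates even in a crystal, and we remove the oscillation by a flux. Fix a radial Schwartz function $\kappa$ of integral one whose Fourier transform is supported in a small disc. The kernel $k(x)=\frac{x}{2\pi|x|^2}\int_{|y|>|x|}\kappa$ is integrable and rapidly decreasing. Put
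\begin{equation}\label{flux}
Y=k*e,\qquad\text{so that}\qquad e-\dv Y=\kappa*e.
\end{equation}
For a crystal $\mathcal C$ we have $\kappa*e_{\mathcal C}=0$, and hence $e_{\mathcal C}=\dv Y_{\mathcal C}$ with $Y_{\mathcal C}$ bounded.

\subsection{Cutting and repairing}
Fix $M_*$ exceeding by two the bounds for $|E|$ in ground states and in crystals. We now also allow $G$ to be a plane or a half-plane. A \emph{pattern} on a region is a triple $(X,E,Z)$, where $X$ is as before, $\|E\|_\infty<M_*$, the set $Z\subset\overline G$ is finite, and \eqref{gauss} holds at distance greater than one from $Z$. Put
\[
\|Z\|=\#Z+\min\sum_{\{z,z'\}}\log(1+|z-z'|),
\]
where the sum runs over the edges of a spanning tree of $Z$. To \emph{cut} along a curve in $\overline G$ is to discard the points of $X$ within $2r_0$ of it and to add points to $Z$ along it with spacing $1/2$. Any two patterns can be pasted along a cut.

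The next lemma is a form of the screening procedure of \cite{ss,as}.

\begin{lemma}\label{repair}
There is $C_*$ with the following property. A pattern on one of the tori above, or on the plane with $G=D$ and $E=O(|x|^{-2})$, can be changed into a state of excess at most $\int e+C_*\|Z\|$. The set $X$ changes only within bounded distance of $Z$.
\end{lemma}
\begin{proof}
Let $W$ be a large constant. Let $U$ be the union of the squares of a grid of side $W$ that come within $W$ of $Z$. Take a cutoff $0\le\eta\le1$ with bounded gradient, equal to $0$ on $U$ and to $1$ at distance one from $U$. Put $X'=X\setminus U$ and
\[
q=\dv(\eta E)+1_G-\rho_{X'}.
\]
This function is bounded independently of $W$, and it equals $1_{G\cap U}$ except within distance two of $\partial U$.

Let $Z'$ be a maximal $W$-separated subset of $Z$. The Voronoi cell of $z\in Z'$ contains $B(z,W/2)$ and meets the support of $q$ only in $B(z,4W)$. Since $z\in\overline G$, the integral $q_z$ of $q$ over this cell lies between $W^2/10$ and $60W^2$ when $W$ is large. The sum $\sum q_z=|G|-\#X'$ is an integer.

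Take a minimal spanning tree of $Z'$ for the distance. Its degrees are at most six. It also minimizes the sum of any increasing function of the edge lengths, so $\sum\log(2+|z-z'|)\lesssim\|Z\|$ over its edges. For the $j$th edge choose a field $F_j$ with
\[
\dv F_j=\chi(\cdot-z)-\chi(\cdot-z'),\qquad \|F_j\|_2^2\lesssim\log(2+|z-z'|).
\]
Adding $\sum t_jF_j$ to $\eta E$ makes all the $q_z$ integers, provided each $t_j$ lies in a prescribed class modulo one. Choose the $t_j\in(-1,1)$ in these classes independently and with mean zero.

Now place the required integer number of new points in each $B(z,W/3)\cap G$. There is room because $r_0$ is small. The remaining error in \eqref{gauss} is a sum of bounded functions of integral zero, one in each $B(z,4W)$. Remove each by a bounded field supported in that disc. The cross terms between $\eta E$ and $t_jF_j$, and between different $t_jF_j$, have expectation zero. The expected increase of $\int|E|^2$ is therefore $O(\|Z\|)$.
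\end{proof}

Consider a pattern on a polygon $\Omega$. Suppose that each side is cut, or the pattern continues across it as a crystal, or the side is outside $\overline G$ and the pattern continues across it by $E=0$. The \emph{cost} of the pattern is
\[
\int_\Omega e-\sum_{\text{crystal sides}}\int Y_{\mathcal C}\cdot\nu+C_*\|Z\|,
\]
where $\nu$ is the outer normal. A piece of crystal costs nothing. A cut of length $\ell$ costs $O(\ell+1)$. When patterns are pasted along sides carrying the same crystal, their costs add, up to the logarithm of the distance between their sets $Z$. By Lemma~\ref{repair}, the total cost of a complete pattern bounds the excess of some state.

We shall also remove small errors in \eqref{gauss}. Let $q$ be supported in a rectangle of fixed width and any greater length. There is a field $F$ supported in the rectangle, with $\dv F=q$ outside a small disc at one end, such that
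\begin{equation}\label{small}
\|F\|_\infty\lesssim\|q\|_1+\|q\|_3.
\end{equation}
Indeed, Bogovski\u\i's solution of the divergence equation on a square maps $L^3$ to $L^\infty$. Use it on consecutive squares, passing the accumulated charge from each to the next.

\section{Local order: counting the defects}
\subsection{A stability inequality on the torus}
Define a measure $m$ on $X$. A defect has mass one, and a hexagonal point $x$ has mass $\sum_y(|x-y|-s_\triangle)^2$, summed over its neighbors.

Where all points are hexagonal, the segments between neighbors form a triangulation by nearly equilateral triangles, six at each vertex. It extends in every direction until it comes near a defect. Mapping the triangles affinely onto those of $\Lambda$ gives orientation-preserving local \emph{charts} $\psi$. They are unique up to symmetries of $\Lambda$ and are locally $(1+C\varepsilon_0)$-bi-Lipschitz. The integral of $\dist^2(D\psi,SO(2))$ over a triangle is at most a constant times the mass of its vertices. On a disc without defects, a chart is single-valued, and it is bi-Lipschitz with the same constant on a concentric disc of comparable radius.

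\begin{proposition}\label{stability}
Every state whose background is a whole torus $\mathbb T$ satisfies $m(\mathbb T)\lesssim\int_{\mathbb T}e$. In particular its excess is nonnegative.
\end{proposition}
\begin{proof}
We may assume that $E$ is a gradient. For a radial function $g$ let
\[
S(g)=\sum_{x\in X}\Big(\sum_{y\ne x}g(|x-y|)-\sum_{\lambda\in\Lambda\setminus\{0\}}g(|\lambda|)\Big),
\]
where $y$ runs over the periodic extension of $X$. Writing the Green functions in terms of the planar heat kernel $p_t$ gives $\int e=\int_0^\infty S(p_t)\,dt$, as in \cite[Lemma 1]{ps}. By Theorem~\ref{universal} the integrand is nonnegative. Rescale so that $s_\triangle=1$. It suffices to show that $S(g)\ge m(\mathbb T)/2$ for $g(r)=e^{-\alpha(r^2-1)}$ and all large $\alpha$.

\paragraph{Distances below $3/2$.}
The Voronoi cells $V_x$ have mean area $\sqrt3/2$. So these distances, compared with the first shell of $\Lambda$, contribute the sum over $x$ of
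\begin{equation}\label{bracket}
\sum_{0<|x-y|<3/2}g(|x-y|)-6+4\sqrt3\,\alpha\big(|V_x|-\sqrt3/2\big).
\end{equation}
Let $x$ be hexagonal, with neighbors at distances $1+\epsilon_y$. Its cell contains $B(x,1/\sqrt3)$ minus six caps. The resulting lower bound for the area is exact for the regular hexagon, and it gives
\begin{equation}\label{area}
|V_x|-\frac{\sqrt3}2\ge\sum_y\Big(\frac{\epsilon_y}{2\sqrt3}-C\epsilon_y^2\Big).
\end{equation}
Since $e^{-t}-1+t\gtrsim\min(t^2,|t|)$, for small $\varepsilon_0$ and large $\alpha$ we have
\[
g(1+\epsilon)-1+2\alpha\epsilon-4\sqrt3\,C\alpha\epsilon^2\ge\epsilon^2\qquad(|\epsilon|\le\varepsilon_0).
\]
Thus \eqref{bracket} is at least $m(\{x\})$.

In a $1$-separated set every Voronoi cell has area at least $\sqrt3/2$, with equality only for the regular hexagon \cite{ft}. By compactness there is $\delta>0$ such that, at each defect $x$, either $|V_x|\ge\sqrt3/2+\delta$ or two points of $B(x,10)$ are closer than $1-\delta$. In the first case \eqref{bracket} is at least one. In the second it is at least $-6-6\alpha$, while the close pair has $g\ge e^{\alpha\delta}$. Half of this term can be spared in all the preceding estimates, and each pair is used by boundedly many $x$. Hence the sum of \eqref{bracket} is at least $m(\mathbb T)$.

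\paragraph{The other shells.}
We use a resummation in the manner of Theil \cite{theil}. Let $\varrho\ge\sqrt3$ be the length of a lattice vector. All but $O(\varrho^2m(\mathbb T))$ points $x$ are farther than $C\varrho$ from the defects. For such $x$, a chart with $\psi(x)=0$ gives points $y_\lambda=\psi^{-1}(\lambda)$, $|\lambda|=\varrho$. They are distinct from each other and from the points of earlier shells. By convexity,
\[
g(|y_\lambda-x|)\ge g(\varrho)-\alpha g(\varrho)\big(|y_\lambda-x|^2-\varrho^2\big).
\]
The number $|y_\lambda-x|^2$ is a smooth function of the edge lengths $1+\epsilon_b$ in a chain of $O(\varrho)$ triangles. Therefore
\[
\sum_{|\lambda|=\varrho}\big(|y_\lambda-x|^2-\varrho^2\big)=\sum_bc_b\epsilon_b+O\Big(\varrho^C\sum_b\epsilon_b^2\Big),
\]
where $b$ runs over the edges within $O(\varrho)$ of $x$, and $c_b=O(\varrho^C)$ depends only on $\varrho$ and $\psi(b)$. By averaging, we may take these coefficients invariant under rotation by $\pi/3$.

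Sum over $x$. Apart from $O(\varrho^2m(\mathbb T))$ edges near defects, every edge receives the same total coefficient. It is positive, as one sees by testing on a dilated lattice. Summing \eqref{area} gives $\sum_b\epsilon_b\le Cm(\mathbb T)$. So this shell contributes at least $-C\alpha\varrho^Cg(\varrho)m(\mathbb T)$ to $S(g)$. The sum of these coefficients over all shells tends to zero as $\alpha\to\infty$.
\end{proof}

\subsection{Consequences for ground states}
\begin{proposition}\label{rough}
A ground state satisfies $\cE_n\lesssim R$ and $m(D)\lesssim R$. For every compactly supported $\varphi\in BV(\mathbb R^2)$,
\begin{equation}\label{bv}
\Big|\int\varphi\,(\kappa*e)\Big|\lesssim|D\varphi|(\mathbb R^2).
\end{equation}
\end{proposition}
\begin{proof}
Take a crystal in $D$ and $E=0$ outside, cut along $\partial D$, and repair. This gives $\cE_n\lesssim R$. Next put the part of the ground state in $D$ into a torus of side comparable to $R$, and fill the rest with a crystal. This needs cuts of length $O(R)$. Since $\int_De\le\cE_n$, Lemma~\ref{repair} and Proposition~\ref{stability} give $m(D)\lesssim R$.

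Let $\Omega$ be a union of unit grid squares bounded by a simple closed curve of length $\ell$. By \eqref{fieldbounds}, $0\le\int_{\Omega\setminus D}e\lesssim\ell$. Cutting along $\partial(\Omega\cap D)$ costs $O(\ell)$. Replacing the ground state in $\Omega\cap D$ by a crystal gives $\int_{\Omega\cap D}e\le C\ell$, by minimality. Placing this piece in a torus of side $O(\ell)$ gives $\int_{\Omega\cap D}e\ge-C\ell$.

Any finite union of grid squares is a signed sum of such regions, with additive perimeter. Replacing $\varphi$ by its averages on grid squares and using the coarea formula, we get $|\int\varphi e|\lesssim|D\varphi|(\mathbb R^2)$. Since $Y$ is bounded, \eqref{flux} gives \eqref{bv}.
\end{proof}

\section{Orientations: convergence to a polycrystal}\label{orient}
By Lemma~\ref{apriori}, the charts of a ground state are defined at every point of $\overline D$ that is farther than a constant from the defects. In particular every point of $\partial D$ is within bounded distance of a defect. Define the \emph{orientation field} by $u_X=(\overline{\partial_z\psi}/|\partial_z\psi|)^6$ where there is a chart, and by $u_X=1$ elsewhere. It does not depend on the choice of chart.

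Let $\UD$ be the unit disc. A \emph{polycrystal} is a function $u\in BV(\UD;S^1)$ whose derivative is concentrated on its jump set $J_u$, and whose jump $[u]=u^+-u^-$ satisfies $\int_{J_u}f(|[u]|)\,d\cH<\infty$.

Fix $p=19/10$, and write $\|\cdot\|_{p,U}$ for the $L^p$ norm with respect to normalized area on $U$. The following lemma is proved in Appendix~\ref{applight}.

\begin{lemma}\label{light}
Let $L$ be at least a large constant $L_0$, and let $r\ge e^L$. If $B(x,4r)\subset D$ and $m(B(x,4r))\le L^2$, then $\|u_X-a\|_{p,B(x,r)}\lesssim L/r$ for some $a\in S^1$.
\end{lemma}

The second part of the next result is the analogue of the compactness theorems of \cite{ll,fgs}.

\begin{proposition}\label{compact}
For every ground state there is a function $\tilde u$ with
\begin{equation}\label{approx}
|D\tilde u|(2D)\lesssim R,\qquad\int_{2D}|u_X-\tilde u|^p\lesssim R^{21/20}.
\end{equation}
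Along a subsequence of any sequence of ground states with $n\to\infty$, the functions $u_X(R\,\cdot)$ converge in $L^1(\UD)$ to a polycrystal.
\end{proposition}
\begin{proof}
Fix $L\ge L_0$. Call a disc \emph{heavy} if its radius is at most $L\sqrt R$ and its mass exceeds $L^2$. Choose disjoint heavy discs one at a time, each with radius at most twice the infimum still available, until none remains. Let $P$ consist of their centers and of a square grid of spacing $L\sqrt R$. Put $\delta(x)=\dist(x,P)\le L\sqrt R$.

The center of a heavy disc of radius $\varrho$ is within $3\varrho$ of $P$. So $B(x,\delta(x)/4)$ is not heavy. If $\delta(x)\ge100e^L$, it follows that $B(x,\delta(x)/8)$ misses $\partial D$, because $\partial D$ is lined with defects. Lemma~\ref{light} then gives $a(x)\in S^1$ with
\[
\|u_X-a(x)\|_{p,B(x,\delta(x)/50)}\lesssim L/\delta(x);
\]
outside $D$ take $a(x)=1$. Comparing overlapping discs along a segment $[x,x']$ on which $\delta\ge100e^L$, we obtain
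\begin{equation}\label{chain}
|a(x)-a(x')|\lesssim\frac L{\min\delta}+L\int_{[x,x']}\frac{ds}{\delta^2}.
\end{equation}

On the Delaunay cell of $P$ with circumcenter $v$, put $\tilde u=a(v)$, or $\tilde u=1$ if $a(v)$ is undefined. Consider a Delaunay edge of length $\ell\ge200e^L$. Along the dual Voronoi edge, $\delta^2=\ell^2/4+s^2$ in a suitable arc length parameter. By \eqref{chain} the jump of $\tilde u$ is $O(L/\ell)$. Hence every edge, long or short, satisfies
\begin{equation}\label{edge}
\int_{\rm edge}|[\tilde u]|\lesssim e^L,\qquad\int_{\rm edge}\min(|[\tilde u]|,e^{-L})\lesssim L.
\end{equation}
Let $x$ lie in the cell of $v$, with $\delta(x)\ge200e^L$. At distance $s$ from $x$ on $[x,v]$ we have $\delta\ge\max(s,\delta(x)-s)$, since the open circumdisc misses $P$. So $|a(x)-\tilde u(x)|\lesssim L/\delta(x)$. Consequently
\[
\int_{2D}|u_X-\tilde u|^p\le C_L\int_{2D}\delta^{-p}\le C_L\,\#(P\cap3D)\,R^{(2-p)/2}.
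\]
A planar graph has at most three times as many edges as vertices, and $\#(P\cap3D)\lesssim R/L^2$. Taking $L=L_0$ proves \eqref{approx} and gives a subsequential limit $u\in BV(\UD;S^1)$.

We may assume that the measures $m(R\,\cdot)/R$ converge weakly. Let $\mu$ be their limit plus Lebesgue measure. For any $L\ge L_0$ and open $U\subset\UD$, at most $3RL^{-2}(\mu(\overline U)+o(1))$ edges meet $RU$. Put $t=e^{-L}$, and let $\Theta(z)$ be $te^{i\Re z/t}$ or $te^{i\Im z/t}$. Then \eqref{edge} and lower semicontinuity give $|D(\Theta\circ u)|\lesssim\mu/L$ as measures.

By the chain rule, the diffuse part of $|Du|$ is at most $C\mu/L$ for every $L$, so it vanishes. The part of $|Du|$ carried by jumps of size at most $e^{-L}$ obeys the same bound. Summing over the disjoint sets $\{e^{-L-1}<|[u]|\le e^{-L}\}$, for integers $L\ge L_0$, gives $\int_{J_u}f(|[u]|)\,d\cH<\infty$.
\end{proof}

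\section{Interfaces: two line tensions}
\subsection{Joining nearly aligned lattices}
The next lemma is the Read--Shockley upper bound \cite{rs} for the Coulomb energy. Elastic versions are in \cite{ll,fgs,st}. The proof is in Appendix~\ref{appjoint}.

\begin{lemma}\label{joint}
Let $0<t\le2$, and take two crystals whose orientations satisfy $|a-b|\le t$. Along any segment of length $\ell$ there is a pattern, on a rectangle of width $O(1/t)$ with its two ends cut, that continues as the first crystal on one side and as the second on the other. Its cost is at most $C(f(t)\ell+1/t)$.
\end{lemma}
We call this pattern a \emph{joint} with parameter $t$. The relative translation of the crystals is arbitrary. In particular, two translates of one crystal can be joined along a long segment at arbitrarily small cost per unit length.

We also need to paste pieces of ground states. Put $K=R^{1/10000}$. Call $x$ \emph{regular} if $B(x,K^4)\subset D$ and $m(B(x,K^4))\le K^{-40}$. By Proposition~\ref{rough}, the irregular points of $D$ have area $O(RK^{48})$. All points of a crystal count as regular. To the piece of a ground state in a polygon $\Omega$ we assign the nominal cost
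\[
\int_\Omega\kappa*e=\int_\Omega e-\int_{\partial\Omega}Y\cdot\nu.
\]

\begin{lemma}\label{match}
Let two rectangles of width at least $K$ meet along a segment $\Gamma$. Let each carry a crystal or a rigid copy of a piece of a ground state, with full background within distance $K$ of $\Gamma$. At points of $\Gamma$ that are regular for both, let $\vartheta$ be the modulus of the difference of the orientations. Elsewhere let $\vartheta=2$. The pieces can be pasted along $\Gamma$ at an additional cost of at most
\[
C\Big(\int_\Gamma f(\vartheta)+K^{-1/3}|\Gamma|+K\Big).
\]
\end{lemma}
\begin{proof}
Near a regular point $x$, all edge lengths are within $K^{-20}$ of $s_\triangle$. So on $B(x,K^3)$ the set $X$ is within $O(K^{-14})$ of a crystal $\mathcal C$. The difference of the two potentials has Laplacian $O(K^{-14})$ there, and oscillation $O(\log K)$ by \eqref{fieldbounds}. The gradient estimate gives $|E-E_{\mathcal C}|\lesssim K^{-2}$ on $B(x,K^2)$. Hence on $B(x,3K)$ the flux and the orientation are also within $O(K^{-2})$ of those of $\mathcal C$.

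Divide $\Gamma$ into intervals of length $K$. Cut along the remainder and along every interval that has no point regular for both sides. On each side of any other interval, take a rectangle of width $CK^{1/2}$ and cut its ends. Replace the pattern in it by the nearby crystal, and interpolate the fields across its far side in a strip of fixed width. The error in \eqref{gauss} is $O(K^{-2})$ and is removed by \eqref{small}. These changes cost $O(K^{1/2})$. Finally insert a joint, whose parameter is the larger of $K^{-1/2}$ and the distance between the two orientations.
\end{proof}

\subsection{The limiting functional}
A \emph{block} of type $(a,b,\nu)$ is a pattern with $G=\mathbb R^2$ on a rectangle that has two sides of length $\ell$ perpendicular to $\nu$. It continues as a crystal of orientation $a$ across the side with outer normal $\nu$, and as a crystal of orientation $b$ across the opposite side. The other two sides are cut.

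A \emph{boundary block} of type $a$ is a pattern with $G=\{\Re z<0\}$ on a rectangle that has a vertical side of length $\ell$ on each side of $\partial G$. It continues as a crystal of orientation $a$ across the left side. The horizontal sides are cut in $\overline G$, and the pattern continues by $E=0$ across the rest of the boundary.

Let $\gamma(a,b,\nu)$ and $\tau(a)$ be the values of
\[
\liminf_{\ell\to\infty}\ \inf\ \frac{\text{cost}}{\ell}
\]
over blocks and boundary blocks of the given type. For a polycrystal $u$, with its trace on $\partial\UD$, define
\begin{equation}\label{functional}
\cF(u)=\int_{J_u}\gamma(u^+,u^-,\nu_u)\,d\cH+\int_{\partial\UD}\tau\big(u(x)\bar x^6\big)\,d\cH(x).
\end{equation}

We shall repeatedly use the following construction. Let $g>\gamma(a,b,\nu)$. Choose a small $t$, and then a nearly optimal block much longer than $t^{-2}$. Place copies of it in a row, and connect each to two prescribed crystals by joints with parameter $t$. In this way \emph{any} two crystals of orientations $a,b$ are joined along any segment of length $\ell$ with normal $\nu$, in a strip of bounded width, at cost at most $g\ell+O(1)$. The same applies to boundary blocks.

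\begin{proposition}\label{tensions}
The functions $\gamma$ and $\tau$ are finite and continuous. One has $0\le\gamma(a,b,\nu)\lesssim f(|a-b|)$, and $\tau\ge c$ for an absolute constant $c>0$.
\end{proposition}
\begin{proof}
Lemma~\ref{joint} bounds $\gamma$ above, and a cut along $\partial G$ bounds $\tau$ above. Attaching a joint shows that replacing an orientation $a$ by $a'$ increases either function by at most $Cf(|a-a'|)$. Also $\gamma(e^{6i\theta}a,e^{6i\theta}b,e^{i\theta}\nu)=\gamma(a,b,\nu)$. So continuity will follow from the lower bounds.

Fill the two halves of a large square torus with crystals of orientations $a$ and $b$. Join them by rows of blocks of types $(a,b,\pm\nu)$; these two types have the same tension. Close up each crystal in the other direction by a joint with small parameter. Lemma~\ref{repair} and Proposition~\ref{stability} give $\gamma\ge0$.

Now let $\epsilon>0$ and suppose that $\tau(a)<\epsilon$. On the torus of large even side $\ell$, take $G=\{0<\Re z<\ell/2\}$. Fill it with a crystal of orientation $a$, closed up as before. Put a row of boundary blocks on one side, and its rotation by $\pi$ on the other. Repair gives a state $(X,E)$ of excess at most $3\epsilon\ell$. We may take $E$ to be the gradient of a periodic function.

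For real $s$, superpose this state and its translate by $\ell/2+is$. The result is a state $(X_s,E_s)$ whose background is the whole torus. Let $\bar E(x)$ be the mean of $E$ on the vertical line $\Re z=x$. It is horizontal, has integral zero, and equals a constant $\bar E_0$ on $[\ell/2,\ell]$. The mean over $s$ of the cross term in $\int|E_s|^2$ is therefore
\[
2\ell\int_0^\ell\bar E(x)\cdot\bar E(x-\ell/2)\,dx=-2\ell^2|\bar E_0|^2\le0.
\]
By Proposition~\ref{stability}, the measures $m_s$ of the sets $X_s$ have mean total mass $O(\epsilon\ell)$.

We bound this mass below. Since $X$ is separated and has $\ell^2/2$ points, the horizontal lines passing within distance one of $X$ have heights of total measure $\gtrsim\ell$. Take such a line, and a strip $\Sigma$ of large fixed width around it. We claim that
\[
m_s(\Sigma)+m_{s+1/10}(\Sigma)\gtrsim1\qquad\text{for every }s.
\]
If the sum is very small, neither set has a defect in $\Sigma$, so both triangulations extend along the whole line. Both sets are then very close to crystals on a disc of radius ten centered where the line meets $\partial G$. They agree on one half of this disc, so the two crystals nearly coincide on it. On the other half they differ by a translation of length $1/10$. This is a contradiction. Integrating the claim over the heights and over $s$ gives $\ell\lesssim\epsilon\ell$.
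\end{proof}

\section{The surface term: matching bounds}
\subsection{The upper bound: building a configuration}
\begin{proposition}\label{upper}
For every polycrystal $u$ one has $\limsup_{n\to\infty}\cE_n/R\le\cF(u)$.
\end{proposition}
\begin{proof}
Let $u_k$ be obtained by rounding $u$ to the nearest vertex of a randomly rotated regular $k$-gon in $S^1$. Apply the coarea formula to $\Re u$ and $\Im u$. Since $Du$ is concentrated on $J_u$, almost surely $u_k\in BV$ and its jump set is contained in $J_u$ up to a null set. At a point of $J_u$ the expectation of $|[u_k]|$ is $O(|[u]|)$.

Fix $s>0$. By Jensen's inequality, the expected contribution of $\{|[u]|\le s\}$ to $\cF(u_k)$ is at most $C\int_{\{|[u]|\le s\}}f(|[u]|)\,d\cH$. The rest of $J_u$ has finite length, and there and on $\partial\UD$ the integrands converge uniformly. Letting $k\to\infty$ and then $s\to0$, we may assume that $u$ has finitely many values.

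By \cite{bcg}, such a function is an $L^1$ limit of functions with the same values and polygonal jump sets, along which $\int_Jg(u^+,u^-,\nu)\,d\cH$ converges for every continuous $g$ with $g(a,b,\nu)=g(b,a,-\nu)$. In particular the convergence is strict in $BV$, so the traces converge too. Thus we may assume that $J_u$ is a finite union of segments.

Dilate by $R$ and put a crystal of the prescribed orientation in each grain. Join adjacent grains by rows of nearly optimal blocks. Along $\partial D$ place nearly optimal boundary blocks, each tangent to the circle, and connect them to the adjacent crystal by joints with small parameter. By continuity of $\tau$, they can be taken from a finite family independent of $n$. The gaps and overlaps between consecutive boundary blocks have width $O(1/R)$ and are absorbed in their cut ends. The background of each differs from $D$ on a set of area $O(1/R)$, and \eqref{small} removes this error. Use cuts in bounded neighborhoods of the finitely many vertices, and put $E=0$ in the remaining exterior.

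For any $\epsilon>0$, sufficiently long blocks give a pattern of cost at most $(\cF(u)+\epsilon)R$ for all large $n$. Lemma~\ref{repair} turns it into a state on $D$, which has exactly $n$ points.
\end{proof}

\subsection{The lower bound: extracting blocks}
\begin{proposition}\label{lower}
If $u_X(R\,\cdot)\to u$ in $L^1(\UD)$ along a sequence of ground states with $n\to\infty$, then $\liminf\cE_n/R\ge\cF(u)$ along that sequence.
\end{proposition}
\begin{proof}
Put
\[
T_R(\varphi)=\frac1R\int\varphi(x/R)\,(\kappa*e)(x)\,dx,
\]
so that $T_R(1)=\cE_n/R$. Pass to a subsequence realizing the lower limit. By \eqref{bv} we may assume that $T_R(\varphi)\to T(\varphi)$ for all compactly supported Lipschitz $\varphi$. We may also assume that the rescaled orientations converge almost everywhere, and that almost every point of $\UD$ is eventually regular after dilation by $R$. By Fubini's theorem the same holds at almost every point of almost every translate of a given segment.

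\paragraph{The limit is a measure.}
Let $S\Subset\UD$ be a square of side $r$. For almost every position of $S$, the restriction of $u$ to $\partial S$ is a pure jump function. Put $\Sigma(S)=\sum_{\partial S\cap J_u}f(|[u]|)$. Sampling gives step functions $v$ on $\partial S$, arbitrarily close to $u$ in $L^1$, with $\sum f(|[v]|)\le\Sigma(S)$.

Take the piece of the ground state in $RS$. Fill the frame between it and the concentric square of twice the size with crystals of orientations $v$, separated by radial joints. Paste them to the ground state by Lemma~\ref{match}. Connect them along the outer square, by joints, to one crystal whose orientation is a value of $v$. Close up that crystal on a torus by joints with small parameter. The repaired state has nonnegative excess. Letting $R\to\infty$ and then $v\to u$ gives
\[
\liminf T_R(1_S)\ge-Cr\,\Sigma(S).
\]
Multiply by $r^{-2}\varphi(x)$, where $x$ is the center of $S$ and $0\le\varphi\in C_c^\infty(\UD)$, and integrate in $x$. Fatou's lemma applies by \eqref{bv}. As $r\to0$ we obtain
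\begin{equation}\label{measure}
T(\varphi)\ge-C\int_{J_u}\varphi\,f(|[u]|)\,d\cH.
\end{equation}
Thus $T$ is a signed Radon measure in $\UD$. Its negative part is absolutely continuous with respect to length on $J_u$.

\paragraph{Grain boundaries.}
Let $\theta$ be the density of $T$ with respect to length on $J_u$. Apply the differentiation theorem on each rectifiable set $\{|[u]|>s\}$, which has finite length. At almost every $x\in J_u$, the blow-ups of $T$ converge to $\theta(x)$ times length on the tangent line, and those of $u$ converge to $u^\pm(x)$ on its two sides.

Take a rectangle $\Omega$ centered at $x$, of length $r$ along the tangent and width $\epsilon r$. Translate it by a uniformly random vector of length at most $\epsilon r/4$. Cut the ends of the piece of the ground state in $R\Omega$, and paste its long sides to crystals of orientations $u^\pm(x)$. This is a block of length $rR$. Let $\varphi_r$ be the expectation of $1_\Omega$. Lemma~\ref{match}, Fatou's lemma and Jensen's inequality give
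\[
r\,\gamma(u^+(x),u^-(x),\nu_u(x))\le T(\varphi_r)+C\epsilon r+o(r)\qquad(r\to0).
\]
Since $T(\varphi_r)/r\to\theta(x)$, we get $\theta\ge\gamma$. Together with \eqref{measure}, this shows that
\begin{equation}\label{interior}
T(\varphi)\ge\int_{J_u}\varphi\,\gamma(u^+,u^-,\nu_u)\,d\cH
\end{equation}
for nonnegative Lipschitz $\varphi$ with compact support in $\UD$.

\paragraph{Straightening the boundary.}
Near $\partial D$ the ground state may change its orientation at any depth between $1$ and $o(R)$. We therefore straighten it in dyadic layers, moving small pieces rigidly.

Divide $\partial\UD$ into arcs $I$ of equal length $r$. Choose $a_I\in S^1$ so that
\[
\omega(r)=\sum_I\int_If\big(|u(x)\bar x^6-a_I|\big)\,d\cH\longrightarrow0\qquad(r\to0).
\]
Let $\Phi(z)=(R+\Re z)e^{i\Im z/R}$, and call $-\Re z$ the depth of $z$. Fix $\delta>0$ much smaller than $r^{3/2}$. Choose $J$ with $d_0=2^{-J}\delta R\in[R^{1/5},2R^{1/5})$, and for $0\le j\le J$ put
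\[
d_j=2^jd_0,\qquad\epsilon_j=d_j^{-1/4}+(d_j/R)^{1/3},\qquad\ell_j=d_j/\epsilon_j.
\]
Then $\sum_jf(\epsilon_j)\lesssim f(\delta^{1/3})+o(1)$ as $R\to\infty$.

Choose $y_j$ uniformly in $[d_j,3d_j/2]$ and $y_{-1}$ uniformly in $[-2d_0,-d_0]$. Layer $j$ consists of the depths between $y_{j-1}$ and $y_j$. Over each arc, divide it at nonrandom values of $\Im z$ into rectangles $P$ of length between $\ell_j/2$ and $\ell_j$. If $t$ is the imaginary part of the center of $P$, let $g_P(z)=e^{it/R}(R+z-it)$. For all possible positions of $P$ we have on it
\begin{equation}\label{rigid}
|g_P-\Phi|\lesssim\ell_j^2/R\le\epsilon_jd_j,\qquad|Dg_P-D\Phi|\lesssim\epsilon_j.
\end{equation}
Put on $P$ the pullback of the ground state by the rigid motion $g_P$. Three operations turn the pieces over $I$ into a boundary block of type $a_I$. We estimate their costs summed over all arcs.

First, cut the ends of the rectangles inside $\{\Re z\le0\}$. In layer $j$ this costs $O(\epsilon_jR)$.

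Second, adjust the pieces of layer zero, whose length is $O(R^{1/4})$. In $\Re z>0$ the field is $\nabla^\perp\Psi$, and by \eqref{fieldbounds} we may take $|\Psi|\lesssim\log^2R$ on the piece. Replace it by $\nabla^\perp(\eta\Psi)$. Here $|\nabla\eta|\lesssim1/K$, the cutoff $\eta$ vanishes near the ends and for $\Re z>2K$, and it equals one for $\Re z<K$ except within $K$ of the ends. Cut the axis $\Re z=0$ where $\eta\ne1$. The background of the piece differs from the half-plane on a set of area $O(\ell_0^3/R)=O(R^{-1/4})$, and \eqref{small} removes this error. By \eqref{fieldbounds}, the flux $Y$ at depth $y_{-1}$ is $o(1)$, and all these adjustments cost at most $o(R)$.

Third, paste along the lines of depth $y_j$ by Lemma~\ref{match}, using a crystal of orientation $a_I$ beyond depth $y_J$. Interpolating linearly between $g_P$ and $\Phi$, we see from \eqref{rigid} and \eqref{approx} that the integral of $|\tilde u\circ g_P-\tilde u\circ\Phi|$ over the band of depths $[d_j,3d_j/2]$ is $O(\epsilon_jd_jR)$. This holds for the pieces of either adjacent layer. The band has area comparable to $Rd_j\ge R^{6/5}$. So the mean error in replacing $\tilde u$ by $u_X$, and the proportion of irregular points, are both $O(R^{-1/20})$. For $j<J$ the mean of $\vartheta$ is thus $O(\epsilon_j+R^{-1/20})$. By Jensen's inequality the expected cost is at most $CRf(\epsilon_j)+O(R^{1-c})$ for some $c>0$.

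For $j=J$ there is a further term, because $u_X\circ\Phi$ must be compared with the prescribed crystal. By $L^1$ convergence and the trace theorem, it is at most $CR(\omega(r)+o(1))$ as $R\to\infty$ and then $\delta\to0$.

It remains to add the nominal costs $\int1_{g_P(P)}\,\kappa*e$. The expectation of $1_P$ is the indicator of an interval in $\Im z$ times a piecewise linear function of the depth. The derivative of that function has size and total variation $O(1/d_j)$. By \eqref{rigid}, the expectation of $1_{g_P(P)}-1_{\Phi(P)}$ has total variation $O(d_j+\epsilon_j\ell_j)=O(\epsilon_j\ell_j)$. By \eqref{bv}, replacing every $g_P(P)$ by $\Phi(P)$ changes the expected sum by $O(R\sum\epsilon_j)$.

The sets $\Phi(P)$ tile an annulus. Outside its outer circle $e\ge0$, and the flux through that circle is $o(R)$. So the expected sum for the sets $\Phi(P)$ is at most $\cE_n-RT_R(\varphi_\delta)+o(R)$, where $\varphi_\delta$ is the expectation of the indicator of $B(0,1-y_J/R)$.

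Every outcome gives boundary blocks of length $rR$. The definition of $\tau$ therefore yields
\[
\sum_Ir\,\tau(a_I)\le\lim\frac{\cE_n}R-T(\varphi_\delta)+C\omega(r)+o(1)\qquad(\delta\to0).
\]
Apply \eqref{interior} to $\varphi_\delta$, let $\delta\to0$, and then let $r\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (i) follows from Proposition~\ref{rough}. Take any sequence of ground states with $n\to\infty$. By Proposition~\ref{compact}, a subsequence of its orientation fields converges to a polycrystal $u$. Along that subsequence, Propositions~\ref{upper} and~\ref{lower} give
\[
\cF(u)\le\liminf\cE_n/R\le\limsup\cE_n/R\le\inf\cF.
\]
So $u$ is a minimizer, and $\cE_n/R\to\min\cF$ along the full sequence. This minimum is finite and positive by Proposition~\ref{tensions}. Since $2\pi R=2\sqrt{\pi n}$, equation \eqref{reduction} gives \eqref{expansion} with $\sigma=2\sqrt\pi\min\cF$.
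\end{proof}

\section{Conclusion}
For large $n$ the maximizers in Mordell's problem consist of grains of the triangular lattice. Their product falls short of the bulk lattice value by the factor $\exp(-\sigma\sqrt n+o(\sqrt n))$. The constant $\sigma$ accounts for the outer boundary and for any grain boundaries, and the outer boundary alone makes it positive.

The result is asymptotic and gives no new exact value of an individual $M_n$. We have characterized $\sigma$ but have not evaluated it. We also do not know whether $\cF$ is minimized by a single grain.

\appendix
\section{Discs with few defects}\label{applight}
We prove Lemma~\ref{light}. As in \cite{ll}, the gain comes from the fact that a nonzero Burgers vector carries a fixed amount of strain energy at each scale.

\paragraph{A rigidity estimate.}
Let $U'\Subset U$ be concentric discs or annuli of fixed shape and size $\varrho$. For a matrix field $\beta\in L^p(U)$ whose curl is a measure, there is a rotation $O$ with
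\begin{equation}\label{rig}
\|\beta-O\|_{p,U'}\lesssim\|\dist(\beta,SO(2))\|_{p,U}+|\curl\beta|(U)/\varrho.
\end{equation}
This is a weak form of the inequality of M\"uller, Scardia and Zeppieri \cite{msz}. To prove it, take $\varrho=1$ and let $\epsilon$ be the right side, which we may assume small. Write $\beta=A\,dz+B\,d\bar z$, so that $\dist(\beta,SO(2))$ is comparable to $||A|-1|+|B|$. Subtracting from $A$ the Beurling transform of $B1_U$ and a Cauchy transform of the curl leaves a holomorphic function $A_0$. As $1<p<2$, we have $\|A-A_0\|_p+\||A_0|-1\|_p\lesssim\epsilon$. By normal families $1/2<|A_0|<2$ near $\overline{U'}$. Interior estimates for the harmonic function $\log|A_0|$ give $|A_0'|\lesssim\epsilon$ on $U'$, and \eqref{rig} follows.

\paragraph{A single-valued frame.}
There are at most $L^2$ defects in $B(x,4r)$. Choose a circle about $x$, with radius in $[2r,3r]$, at distance at least $r/(10L^2)$ from all of them. We work inside it. Put a disc of radius $L^4$ about each defect. Whenever two discs meet, \emph{merge} them into a disc containing both, whose radius is the sum of their radii. We obtain disjoint discs of total radius at most $L^6$, whose boundaries are at distance at least $L^4$ from the defects.

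Cover one of these boundaries by a chain of $O(L^2)$ overlapping discs of radius $L^4/4$. By \eqref{rig}, on each of them $D\psi$ is within $O(L^{-3})$ of a rotation in the mean. So these rotations change by $O(1/L)$ in one circuit. The rotational part of the monodromy of $\psi$ is a sixth root of unity, and hence is trivial. Thus $\beta=D\psi$ is a single-valued, bounded, closed form outside the discs, with periods in $\Lambda$.

A \emph{cover} is a family of disjoint discs that contains these initial discs, each member containing at least one. Let $c_j$ be their centers and $b_j\in\Lambda$ the periods around them. Put
\[
\omega=\sum_j|b_j|\delta_{c_j},\qquad V=\sum_j|b_j|.
\]
Every cover has $V\lesssim L^6$. Suppose that its total radius is at most $s$. Redefine $\beta$ in each disc as the pullback of its boundary values under radial projection. Then $\curl\beta=\sum b_j\delta_{c_j}$, and the integral of $(1+|\beta|)^p$ over the discs is $O(s^2)$.

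Let $\mathcal W(U)$ be the integral of $\dist^2(\beta,SO(2))$ over the part of $U$ outside the discs. Its total is $O(L^2)$. For $\varrho\ge s^{40}$, inequality \eqref{rig} gives
\begin{equation}\label{rig2}
\varrho\,\|\beta-O\|_{p,U'}\lesssim\mathcal W(U)^{1/2}+\omega(U)+1/s.
\end{equation}

\paragraph{Improving a cover.}
Put $c_0=100^{-17}$, and suppose that $s\ge e^{c_0L}$ and $s^{100}\le r$. We claim that there is a cover of total radius at most $s^{100}$ with
\begin{equation}\label{improve}
V'\lesssim L+L^{-1/3}V.
\end{equation}
Put $\epsilon=L^{-1/2}$ and consider the scales $\varrho=1000^k$ in $[s^{40},s^{50}]$. There are $\gtrsim L$ of them. Call an atom $z$ of $\omega$ \emph{good} at scale $\varrho$ if
\[
\omega(B(z,10\varrho))\le(1+\epsilon)\,\omega(B(z,\varrho/10)).
\]
These masses lie between $1$ and $CL^6$, so each atom fails to be good at $O(\epsilon^{-1}\log L)$ scales.

At each scale choose a maximal $10\varrho$-separated set of good atoms $z_i$. Put $B_i=B(z_i,\varrho/10)$ and $A_i=\{\varrho<|z-z_i|<4\varrho\}$. The annuli of one scale are disjoint. The good atoms outside $\bigcup B_i$ have mass at most $\epsilon V$. If $y\in A_i$, then
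\[
\omega(B(y,5\varrho))\ge\omega(B_i)\ge\max\{1,\epsilon^{-1}\omega(B(y,\varrho/2))\}.
\]
Since $V\lesssim\epsilon^{-12}$, a point $y$ lies in annuli of only boundedly many scales. Hence there is a scale at which $\sum_i\mathcal W(A_i)\lesssim L$ and the mass outside $\bigcup B_i$ is $O(L^{-1/3}V)$.

At this scale let $b^i$ be the sum of the $b_j$ with $c_j\in B_i$. Test $\curl(\beta-O)$ against a cutoff equal to one on $B(z_i,2\varrho)$ and supported in $B(z_i,3\varrho)$. By \eqref{rig2},
\[
|b^i|\lesssim\mathcal W(A_i)^{1/2}+\epsilon\,\omega(B_i)+1/s.
\]
Either $b^i=0$ or $|b^i|\ge1$. In both cases it follows that $|b^i|\lesssim\mathcal W(A_i)+\epsilon\,\omega(B_i)$. Merging the $B_i$ with the old discs gives a cover satisfying \eqref{improve}.

Start with $s=e^{c_0L}$ and apply the claim fifteen times. The final cover has $V\lesssim L$ and $s^{100}\le r$. Now \eqref{rig2} on $B(x,2r)$ gives $\|\beta-O\|_{p,B(x,r)}\lesssim L/r$. Outside the discs $u_X$ is a Lipschitz function of $\beta$, and the discs contribute $O((s/r)^{2/p})=O(1/r)$ to the norm. This proves the lemma.\qed

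\section{A row of nearly incompressible dislocations}\label{appjoint}
We prove Lemma~\ref{joint}. If $t$ is not small, a cut suffices. Otherwise, by passing through an intermediate crystal, we may assume that the angle between the crystals is comparable to $t$. After a rotation they are $\psi_\pm^{-1}(\Lambda)$, where $\psi_\pm(x)=e^{\pm i\theta}x+c_\pm$ and $s=\sin\theta$ is comparable to $t$.

\paragraph{The positions.}
In the variable $y=sx$ we have $\psi_+-\psi_-=2iy+c_+-c_-$. The set $\Lambda'$ on which this lies in $\Lambda$ is a translated triangular lattice of fixed size, Bollmann's O-lattice. Choose a path $(y_k)$ in $\Lambda'$ that uses two adjacent edge directions and stays within bounded distance of the rescaled line. It meets the walls of the Voronoi cells of $\Lambda'$ only at the midpoints $p_k$ of its edges. Let $d=\dist(p_k,\Lambda')$.

Choose a function $\eta$, smooth off the $p_k$, that equals $1$ on one side of the path and $0$ on the other, except in thin lenses around the arcs $p_{k-1}y_kp_k$. The closed lenses meet the walls only at their tips, and $\eta$ is homogeneous of degree zero near each $p_k$. Finitely many local models suffice. Put
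\[
\Psi(y)=\eta(y)\big(\dist(y,\Lambda')^2-d^2\big),\qquad\psi(x)=\psi_-(x)+i\nabla\Psi(sx)\pmod\Lambda.
\]
Across a wall, $i\nabla\Psi$ jumps by an element of $\Lambda$. So $\psi$ is a smooth map to $\mathbb R^2/\Lambda$ away from the \emph{cores} $p_k/s$. Outside the lenses it equals $\psi_+$ or $\psi_-$. Since the Hessian is symmetric,
\[
\det D\psi=1+s^2q(sx),\qquad q=\det\nabla^2\Psi-\tr\nabla^2\Psi,
\]
and $q=0$ outside the lenses. Near $p_k$, in each Voronoi cell, $\Psi$ is a sum of homogeneous functions of degrees one and two. The Hessian of the first has determinant zero. Hence $|q|\lesssim|y-p_k|^{-1}$ and $|\nabla q|\lesssim|y-p_k|^{-2}$.

Let $r$ be the distance from $x$ to the cores. In the strip $r\lesssim1/s$,
\begin{equation}\label{strain}
|D\psi-I|\lesssim r^{-1},\qquad|D^2\psi|+|\det D\psi-1|\lesssim r^{-2}.
\end{equation}
Cover discs of large fixed radius about the cores by points of $Z$, and put $E=0$ in them. Outside these discs take $X=\psi^{-1}(0)$.

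\paragraph{The field.}
By a partition of unity write $q=\sum q_k$, where $q_k$ is supported within bounded distance of $p_k$ and is singular only there. For unit vectors $v$ put
\[
F_k(p_k+\varrho v)=-\frac v\varrho\int_\varrho^\infty q_k(p_k+\varrho'v)\varrho'\,d\varrho',\qquad F(x)=s\sum_kF_k(sx).
\]
Off the cores, $\dv F=\det D\psi-1$, $|F|\lesssim r^{-1}$ and $|\nabla F|\lesssim r^{-2}$. The field $F$ is supported in the strip.

Near $x_j\in X$, lift $\psi$ so that $\psi(x_j)=0$. The function $\chi(x-x_j)-\chi(\psi(x))\det D\psi$ has integral zero. Write it as $\dv G_j$, using Bogovski\u\i's operator with a radial weight on $B(x_j,2r_0)$. By Piola's identity,
\[
E=\adj(D\psi)\,E_\triangle(\psi)+F+\sum_jG_j
\]
satisfies \eqref{gauss}. Outside the strip it is the field of the appropriate crystal. Also $|E|<M_*$ if the core discs are large enough.

\paragraph{The cost.}
For an affine map $\psi$ with derivative $A$, the field $\adj(A)E_\triangle(\psi)+\sum G_j$ has the form $\mathbf E(A,\psi(x))$. Here $\mathbf E(A,\xi)$ is smooth, $\Lambda$-periodic in $\xi$, and equal to $E_\triangle$ for $A=I$. By \eqref{strain},
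\[
E=\mathbf E(D\psi,\psi)+F+O(r^{-2}).
\]
The mean of $|\mathbf E(A,\cdot)|^2$ is invariant when $A$ is conjugated by any of the twelve linear symmetries of $\Lambda$. Its differential at $I$ is therefore a multiple of the trace. Moreover $\tr(A-I)=\det A-1+O(|A-I|^2)$, and the mean of $\mathbf E(A,\cdot)$ is $O(|A-I|)$. For $A=D\psi(x)$ and $F=F(x)$, it follows that the mean in $\xi$ of $|\mathbf E(A,\xi)+F|^2$ is $w+O(r^{-2})$.

The oscillating part of this function of $\xi$ is $\dv_\xi\mathbf Y(A,F,\xi)$, where $\mathbf Y$ is its convolution with the kernel $k$ of \eqref{flux}. By \eqref{strain} and the bound for $\nabla F$,
\[
e=\dv_x\big[(D\psi)^{-1}\mathbf Y(D\psi,F,\psi)\big]+O(r^{-2}).
\]
Outside the strip the error vanishes and the bracket is the crystal flux $Y_{\mathcal C}$.

A segment of length $\ell$ has $O(s\ell+1)$ cores. Each contributes $O(\log(1/s))$ to $\int r^{-2}$ and to $\|Z\|$, and $O(1)$ through its core disc. Cutting the two ends costs $O(1/s)$. The total is $O(f(t)\ell+1/t)$.\qed

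\end{document}
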